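\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage[margin=1in]{geometry}

\title{\bf The slice genus and the sl(n) Rasmussen invariants of knots are NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\maketitle

\begin{abstract}
We prove that computing the smooth slice genus of a knot in $S^3$ is NP-hard, and that the same is true of Rasmussen's invariant and of each of its $sl_n$ analogues, even for topologically slice knots. To a graph we assign a knot on which all these invariants equal an explicit integer minus the independence number of the graph. The lower bound comes from D. Krasner's equivariant $sl_n$ complex, which we estimate in homological degree zero after setting the equivariant parameters to zero.
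\end{abstract}

\section{Introduction}

In \cite{Ra}, J. Rasmussen extracted from E.S. Lee's deformation \cite{Lee} of Khovanov homology an integer $s(K)$ with $|s(K)|\le 2g_4(K)$, where $g_4$ is the smooth slice genus. B. Gornik \cite{G} found a similar deformation of the $sl_n$-homology of M. Khovanov and L. Rozansky \cite{KR}, and A. Lobb \cite{Lo1} and H. Wu \cite{Wu} derived genus bounds from it. Invariants of this kind are now standard tools for determining slice genera; see \cite{DHJM} for a recent example. They are obtained by linear algebra on complexes of exponential size. One would like to know whether they, or the slice genus itself, can be computed efficiently in some other way. We show that they cannot, unless P $=$ NP.\\

\textbf{Equivariant $\mathbf{sl_n}$-homology} \ D. Krasner \cite{Kr1} placed all these deformations in one family. He made the coefficients of
$$w(x)=x^n+a_{n-2}x^{n-2}+\dots+a_1x+a_0$$
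into graded variables, and obtained a complex of free modules over $R=\mathbb{Q}[a_0,\dots,a_{n-2}]$. Two specializations matter to us.

\begin{itemize}
\item Setting every $a_i$ to zero gives the Khovanov-Rozansky complex.
\item Giving the $a_i$ complex values for which $w$ has distinct roots gives a filtered complex, and from it a number $\varphi_w(K)$ with $|\varphi_w(K)|\le g_4(K)$.
\end{itemize}

We write $s_n$ for $\varphi_w$ when $w=x^n-1$. In our normalization $s_n$ is $1$ on the right-handed trefoil, and $s_2=s/2$. The principle behind \cite{Kr1} is that a graded complex over $R$ is controlled by its reduction modulo the $a_i$. Thus one estimate in the first specialization gives information about all those of the second kind.\\

\textbf{Complexity of the genus} \ Deciding whether the Seifert genus of a knot in $S^3$ is at most $g$ is in NP by I. Agol, J. Hass and W. Thurston \cite{AHT}, and in co-NP by M. Lackenby \cite{La}. So it is not NP-hard unless NP $=$ co-NP.

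In dimension four, the closest earlier result concerns links. A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer \cite{MRST} proved that the $4$-ball Euler characteristic of a link is NP-hard to compute; see also D. Koenig and A. Tsvietkova \cite{KT} for related problems. That reduction encodes a formula in a link with many components. The Jones polynomial is \#P-hard \cite{JVW}, and hence so are the ranks of Khovanov homology, but this says nothing about the single integer $s(K)$. We know of no earlier hardness result for the slice genus of knots, or for $s$.

Write $\alpha(G)$ for the largest number of pairwise non-adjacent vertices in a graph $G$.

\begin{theorem}\label{main}
There is a polynomial-time algorithm which, given a graph $G$ without isolated vertices, produces an integer $c_G$ and a diagram of a knot $K_G$ such that
$$g_4(K_G)=\varphi_w(K_G)=c_G-\alpha(G)$$
for every $n\ge2$ and every $w$ of degree $n$ with distinct roots.
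\end{theorem}

\begin{theorem}\label{hard}
Fix $n\ge 2$, and let knots in $S^3$ be given by diagrams.
\begin{itemize}
\item[$1)$] Given $K$ and an integer $g$, it is NP-hard to decide whether $g_4(K)\le g$, and NP-hard to decide whether $s_n(K)\le g$.
\item[$2)$] Deciding whether $s_n(K)=0$ is both NP-hard and co-NP-hard.
\item[$3)$] For some $\varepsilon>0$ it is NP-hard to approximate $g_4(K)$ within a factor $1+\varepsilon$.
\item[$4)$] Statements $1)$ and $2)$ remain true for topologically slice knots.
\end{itemize}
\end{theorem}

The mechanism is as follows. In its extreme homological degree, a full twist on four alternately oriented strands behaves like a choice between the two planar ways of capping them off. For $n=2$ this is familiar from the work of M. Sto\v{s}i\'c \cite{St}, L. Rozansky \cite{Ro} and M. Willis \cite{Wi}, and it underlies the Rasmussen invariant in connected sums of $S^1\times S^2$ of C. Manolescu, M. Marengon, S. Sarkar and Willis \cite{MMSW}. We prove the form we need for all $n$. A long twisted strip then forces two distant places in a diagram to make the same choice. Every system of choices gives a surface in $B^4$, and the homology shows that the best of these has minimal genus. Finding the best one is the independent set problem. In spirit this resembles N. Heuer's theorem \cite{He} that commutator length in free groups is NP-hard.

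Section $2$ recalls the equivariant complex and sets up the inequalities with which we calculate. In section $3$ we estimate the full twist and determine the slice genus of a large class of knots. Section $4$ assigns such a knot to a graph and proves the two theorems. Section $5$ contains some consequences and the questions we leave open.

\section{Equivariant complexes}

\textbf{Basic definitions:} Fix $n\ge2$. Our diagrams are oriented, and may contain thick edges in the sense of \cite{KR} as well as crossings. A closed diagram $D$ has a Khovanov-Rozansky complex $C(D)$ over $\mathbb{Q}$, with homology $H(D)$ and Poincar\'e polynomial
$$P(D)=\sum_{i,j}t^iq^j\dim H^{i,j}(D).$$
Let $D_+$, $D_-$, $D_0$ and $D_1$ agree outside a disk, in which they have a positive crossing, a negative crossing, the oriented smoothing and a thick edge. Then $C(D_\pm)$ are the mapping cones
\begin{align*}
C(D_+)&=\big[\,C(D_1)\{n\}\longrightarrow C(D_0)\{n-1\}\,\big] &&\text{in degrees } -1,0,\\
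C(D_-)&=\big[\,C(D_0)\{1-n\}\longrightarrow C(D_1)\{-n\}\,\big] &&\text{in degrees } 0,1.
\end{align*}
[The other convention in the literature replaces each link by its mirror image.] We use three further facts from \cite{KR}.

\begin{itemize}
\item Reidemeister moves away from the thick edges do not change $P$.
\item A disjoint circle multiplies $P$ by $[n]=q^{1-n}+q^{3-n}+\dots+q^{n-1}$.
\item A diagram without crossings has homology only in degree $i=0$.
\end{itemize}

\textbf{Specializing the coefficients:} Let $D$ be a diagram of a knot $K$. Give $a_i$ the degree $2(n-i)$ and put $\mathbf{a}=\langle a_0,\dots,a_{n-2}\rangle\subset R$. The equivariant complex $C_R(D)$ of \cite{Kr1} is a bounded complex of finitely generated free graded $R$-modules, and $C_R(D)/\mathbf{a}C_R(D)=C(D)$.

Giving the $a_i$ complex values produces a complex $C_w(D)$. It has an increasing filtration, whose $j$-th step is spanned by the images of the homogeneous elements of degree at most $j$. The following theorem is due to Lobb \cite{Lo1} and Wu \cite{Wu}; we quote it in the form given by L. Lewark and Lobb \cite{LL}.

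\begin{theorem}\label{LW}
Suppose that $w$ has distinct roots. The homology of $C_w(D)$ has dimension $n$ and lies in homological degree $0$. The degrees $j_1\le\dots\le j_n$ of its associated graded space are invariants of $K$, and
$$|j_r-2r+n+1|\le 2(n-1)g_4(K)\qquad\text{for } 1\le r\le n.$$
\end{theorem}

We define
$$\varphi_w(K)=\frac{j_1+n-1}{2(n-1)},$$
so that $|\varphi_w(K)|\le g_4(K)$. For $w=x^n-1$ this invariant $s_n$ is a concordance homomorphism \cite{Lo2}. It equals the Seifert genus on strongly quasipositive knots \cite{Le,Li}.

The next statement is the standard passage from the undeformed theory to the deformed ones.

\begin{proposition}\label{lift}
If $H^{0,j}(K)=0$ for all $j<(n-1)(2g-1)$, then $\varphi_w(K)\ge g$ for every $w$ with distinct roots.
\end{proposition}

\emph{Proof:} Choose homogeneous bases in $C_R(D)$. If the differential has an entry which is a nonzero constant, a homogeneous change of basis splits off a summand $R\xrightarrow{1}R$. Repeating this, we write $C_R(D)$ as the sum of a contractible complex and a complex $M$ whose differential has all its entries in $\mathbf{a}$. Reducing modulo $\mathbf{a}$ gives $M/\mathbf{a}M\cong H(K)$. Hence $M^0$ is zero in degrees below $(n-1)(2g-1)$.

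The splitting is graded, so it specializes to a splitting of filtered complexes, and the contractible summand contributes no homology. Therefore $j_1\ge(n-1)(2g-1)$, which says that $\varphi_w(K)\ge g$. $\square$\\

\textbf{Skein inequalities:} A \emph{combination} is a finite formal sum $\sum c_\lambda T_\lambda$, where the $T_\lambda$ are diagrams in a disk with the same oriented boundary and $c_\lambda\in\mathbb{N}[t^{\pm1},q^{\pm1}]$. Its \emph{height} is the largest exponent of $t$ in the coefficients. It is \emph{flat} if none of the $T_\lambda$ has a crossing. We write
$$T\le\sum c_\lambda T_\lambda$$
if, for every way of closing up these diagrams by one and the same outside diagram, the corresponding inequality of Poincar\'e polynomials holds coefficient by coefficient. Such inequalities can be chained, and can be applied inside larger diagrams.

\begin{lemma}\label{skein}
At any crossing we have
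\begin{gather}
D_+\le q^{n-1}D_0+t^{-1}q^{n}D_1,\qquad D_-\le q^{1-n}D_0+tq^{-n}D_1,\label{cone}\\
D_+\le t^{-2}q^{2n}D_-+(q^{n-1}+t^{-1}q^{n+1})D_0,\label{pos}\\
D_-\le t^{2}q^{-2n}D_++(q^{1-n}+tq^{-n-1})D_0.\label{neg}
\end{gather}
\end{lemma}

\emph{Proof:} Each of the two cones gives a long exact sequence, in which the dimension of a term is at most the sum of the dimensions of its neighbors. Applied to $H(D_\pm)$ this gives (\ref{cone}). Applied to $H(D_1)$ it gives
$$D_1\le qD_0+t^{-1}q^nD_-,\qquad D_1\le q^{-1}D_0+tq^{-n}D_+.$$
Substituting these in (\ref{cone}) gives (\ref{pos}) and (\ref{neg}). $\square$\\

By (\ref{cone}), a diagram with $\nu$ negative crossings is bounded by a flat combination of height at most $\nu$. A closed flat combination of negative height contributes nothing in homological degree $0$. For a clasp of two oppositely oriented strands, (\ref{pos}) and (\ref{neg}) are the numerical form of Krasner's simplification in \cite{Kr2}.

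\section{Twists and switches}

\textbf{The full twist on four strands:} Four points in a row have two planar matchings,
$$a=(12)(34)\qquad\text{and}\qquad b=(14)(23).$$
If the points are oriented alternately, both matchings can be oriented compatibly. Let $A$ and $B$ be the four-strand tangles having $a$, respectively $b$, at both ends, as in figure \ref{AB}. In terms of the usual cap-cup diagrams $e_i$, we have $A=e_1e_3$ and $B=e_2e_1e_3e_2$.

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.5,thick]
\draw (0,0) arc (180:0:.5); \draw (2,0) arc (180:0:.5);
\draw (0,4) arc (180:360:.5); \draw (2,4) arc (180:360:.5);
\node at (1.5,-.9) {$A$};
\begin{scope}[xshift=7cm]
\draw (0,0) arc (180:0:1.5); \draw (1,0) arc (180:0:.5);
\draw (0,4) arc (180:360:1.5); \draw (1,4) arc (180:360:.5);
\node at (1.5,-.9) {$B$};
\end{scope}
\end{tikzpicture}
\caption{The tangles $A$ and $B$}
\label{AB}
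\end{figure}

Let $\sigma_i$ be the \emph{left-handed} braid generator. It is a negative crossing when its two strands point the same way, and a positive crossing when they point in opposite ways. Put
$$Y=\sigma_2\sigma_1\sigma_3\sigma_2,\qquad \Delta=Y\sigma_1\sigma_3.$$
Thus $Y$ crosses the pair of strands $1,2$ with the pair $3,4$, and $\Delta$ is the half twist. The full twist is $\Delta^2=Y^2\sigma_1^2\sigma_3^2$.

\begin{proposition}\label{twist}
If the four strands are oriented alternately, then
$$\Delta^2\le q^{2n-2}A+q^{4n-4}[n]^2B+Z,$$
where $Z$ is a flat combination of height at most $-1$.
\end{proposition}

\emph{Proof:} We begin with $Y$. Its two crossings $\sigma_2$ are positive, and their oriented smoothing is $e_2$. Its crossings $\sigma_1$ and $\sigma_3$ are negative. Apply (\ref{cone}) to the two positive crossings. We obtain $q^{2n-2}e_2\sigma_1\sigma_3e_2$, together with terms of height at most $-1$ which have two negative crossings. The latter are bounded by a flat combination of height at most $1$.

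Now apply (\ref{neg}) to the crossing $\sigma_1$ of $e_2\sigma_1\sigma_3e_2$. Changing this crossing gives $B$ after a Reidemeister $2$ move. Smoothing it gives $e_2\sigma_3e_2$, which is $e_2$ after a Reidemeister $1$ move. Altogether
$$Y\le t^2q^{-2}B+(\text{flat, of height at most }1).$$
The product $B\cdot B$ is $B$ together with two circles, so
\begin{equation}\label{Y2}
Y^2\le t^4q^{-4}[n]^2B+(\text{flat, of height at most }3).
\end{equation}

For $i=1,3$ the crossings of $\sigma_i^2$ are positive. By (\ref{pos}) and Reidemeister moves,
$$\sigma_i^2\le t^{-2}q^{2n}\cdot 1+(q^{n-1}+t^{-1}q^{n+1})e_i.$$
Insert this in $Y^2\sigma_1^2\sigma_3^2$. If one of the two pairs of strands is capped off, the cap can be pulled through the other pair by Reidemeister $2$ moves. Hence $Y^2e_1$, $Y^2e_3$ and $Y^2e_1e_3$ may be replaced by $e_1$, $e_3$ and $A$. These terms contribute $q^{2n-2}A$ and a flat combination of negative height. The remaining term is $t^{-4}q^{4n}Y^2$. By (\ref{Y2}) it contributes $q^{4n-4}[n]^2B$ and a flat combination of negative height. $\square$\\

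The coefficients of $A$ and of $B$ both have lowest term $q^{2n-2}$. This is the degree of a cobordism made of two saddles, and it is the reason that the estimates below are sharp.\\

\textbf{Switch diagrams:} A \emph{switch diagram} consists of the following.

\begin{itemize}
\item Disjoint disks in the plane, called \emph{feet}, arranged in $d$ ordered pairs.
\item An oriented tangle diagram in the complement of the feet, without thick edges, all of whose $x$ crossings are positive. It has four endpoints on each foot, alternately entering and leaving.
\item For each foot, one of the four gaps between its endpoints, called the \emph{exit}.
\end{itemize}

Cutting the boundary of a foot at its exit puts the four endpoints in a row. The two planar ways of joining them inside the foot are then named $a$ and $b$. Note that moving the exit to an adjacent gap exchanges the names.

A \emph{state} $\xi$ assigns $a$ or $b$ to each pair of feet. Filling both feet of each pair accordingly gives a positive link diagram $D_\xi$. Let $O(\xi)$ be its number of Seifert circles.

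We associate a link to a switch diagram as follows. For each pair, lead the four endpoints of the first foot, without crossings, into four parallel strands leaving through the exit. Run this \emph{strip} to the exit of the second foot, and attach it there in the same manner. The strips avoid the other feet and the crossings of the tangle. They pass over the tangle, and they lie at different heights, so that of two strips one is always above the other. If the orientations at the two ends of a strip disagree, insert one half twist $\Delta$ inside its second foot, after which they agree.

Let $\nu$ be the number of negative crossings in the diagram so far, and put $r=\nu+1$. Finally, at the start of each strip and inside its first foot, insert $r$ consecutive \emph{boxes}, each containing the full twist $\Delta^2$. The boxes do not change the number of components.

\begin{lemma}\label{retract}
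Suppose that a strip is interrupted, before or among its boxes, by a copy of $A$ or $B$. Then the part of the strip beyond the interruption can be deleted, and the second foot filled with $a$ or $b$ respectively, by Reidemeister moves in a neighborhood of that part.
\end{lemma}

\emph{Proof:} The four strands run inside a tube $D^2\times I$, through four points placed symmetrically on a diameter of $D^2$. At each half twist the diameter turns by $\pi$. Draw $a$ and $b$ in the plane spanned by the diameter and the axis of the tube, so that they are invariant under rotation by $\pi$ about the axis. The two caps can then be pushed along the tube to its far end, turning with the diameter, and they arrive as the same matching. The tube is disjoint from the rest of the link. $\square$

\begin{theorem}\label{switch}
Suppose that the link associated to a switch diagram is a knot $K$, and define $g$ by
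$$2g-1=\min_\xi\big(2d+x-O(\xi)\big).$$
Then $g_4(K)=\varphi_w(K)=g$ for every $n\ge2$ and every $w$ with distinct roots.
\end{theorem}

\emph{Proof:} Fix a state $\xi$. Four parallel, alternately oriented strands are turned into $A$ by two oriented saddles, between strands $1,2$ and $3,4$. They are turned into $B$ by two oriented saddles, between strands $2,3$ and then $1,4$. Do this at the start of every strip, as prescribed by $\xi$. By Lemma \ref{retract} the resulting link is that of $D_\xi$, and Seifert's algorithm gives it a surface of Euler characteristic $O(\xi)-x$.

So $K$ bounds an oriented surface in $B^4$ of Euler characteristic $O(\xi)-x-2d$. This surface is built from disks and bands, so it has no closed components. Its boundary is connected, so it is connected. Choosing the best state, we get $g_4(K)\le g$.

For the lower bound, put $M=q^{2n-2}A+q^{4n-4}[n]^2B$. Apply Proposition \ref{twist} to the boxes of a strip in order, stopping in each term as soon as $M$ appears. With products read along the strip, this gives
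$$\Delta^{2r}\le Z^r+\sum_{j=0}^{r-1}Z^j\,M\,\Delta^{2(r-1-j)}.$$
Do this in all $d$ strips and expand. In a given term, call a strip \emph{unbroken} if it contributes $Z^r$, and \emph{broken at $j$} otherwise. Thick edges occur only in the factors $Z$. These lie inside the first feet, ahead of any interruption, and no other strip passes over them. We may therefore apply Lemma \ref{retract} to every broken strip. Afterwards all the remaining crossings are among those which were originally outside the boxes.

If some strip is unbroken, the coefficient of the term has height at most $-r$, and the diagram has at most $\nu<r$ negative crossings. Such a term contributes nothing in homological degree $0$.

If all strips are broken, only the $x$ positive crossings remain. The term then contributes in degree $0$ only if it contains no factor $Z$, that is, only if every strip is broken at $0$. In that case its diagram is $D_\xi$ for some state $\xi$, and its coefficient is a polynomial in $q$ with lowest term $q^{2(n-1)d}$. By (\ref{cone}), the part of $P(D_\xi)$ in homological degree $0$ is at most $q^{(n-1)x}[n]^{O(\xi)}$. The lowest power of $q$ contributed by the term is thus at least
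$$(n-1)\big(2d+x-O(\xi)\big)\ge(n-1)(2g-1).$$

We conclude that $H^{0,j}(K)=0$ for $j<(n-1)(2g-1)$. Proposition \ref{lift} and Theorem \ref{LW} now give $g\le\varphi_w(K)\le g_4(K)\le g$. $\square$

\section{Reduction from independent sets}

\textbf{The link of a graph:} Let $G$ be a graph with $d$ edges and no isolated vertices. Direct its edges arbitrarily. For each vertex $v$ draw a thin rectangular annulus $N_v$ in the plane, placing these annuli side by side in a row. Orient $\partial N_v$ as the boundary of $N_v$.

For each edge at $v$, place a foot across the top side of $N_v$, and erase the part of $\partial N_v$ inside it. What remains is a collection of $4d$ arcs without crossings, whose endpoints alternate around each foot. A foot can be filled in two ways, shown in figure \ref{foot}. One restores $\partial N_v$, and we call it \emph{joined}. The other gives the boundary of $N_v$ cut across at this place, and we call it \emph{cut}.

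\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=.7,thick]
\fill[black!12] (-2.4,-.5) rectangle (2.4,.5);
\draw (-2.4,.5)--(2.4,.5); \draw (-2.4,-.5)--(2.4,-.5);
\draw[dashed,thin] (0,0) circle (1.3);
\node at (0,-1.9) {joined};
\begin{scope}[xshift=7.5cm]
\filldraw[fill=black!12] (-2.4,.5)--(-.9,.5) arc (90:-90:.5)--(-2.4,-.5);
\filldraw[fill=black!12] (2.4,.5)--(.9,.5) arc (90:270:.5)--(2.4,-.5);
\draw[dashed,thin] (0,0) circle (1.3);
\node at (0,-1.9) {cut};
\end{scope}
\end{tikzpicture}
\caption{The two fillings of a foot, with the annulus shaded}
\label{foot}
\end{figure}

Pair the two feet belonging to each edge $u\to v$. At the foot on $N_u$, take as exit the top gap, which lies \emph{outside} $N_u$. At the foot on $N_v$, take as exit one of the two side gaps, which lie \emph{inside} $N_v$. The endpoints next to the exit are those numbered $1$ and $4$, so
$$a=\text{cut at }u\text{ and joined at }v,\qquad b=\text{joined at }u\text{ and cut at }v.$$
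A state is therefore a choice, for each edge of $G$, of the one endpoint at which to cut.

Let $I(\xi)$ be the set of vertices whose annulus is not cut in the state $\xi$. It is an independent set, since every edge cuts one of its endpoints. Conversely, every independent set is contained in some $I(\xi)$, since each edge has an endpoint outside it. An annulus with $k\ge1$ cuts has $k$ boundary circles, and an uncut annulus has two. There are $d$ cuts in all, so the state $\xi$ has
\begin{equation}\label{circles}
d+2|I(\xi)|
\end{equation}
circles, and the largest value of this number is $d+2\alpha(G)$.

Draw the strips as arches above the row of annuli, any two of which meet at most once. A strip crosses the arcs only once, just outside its exit in $N_v$. Let $L$ be the associated link, and let $l$ be its number of components. Every component contains one of the arcs, so $l\le4d$.\\

\textbf{From the link to a knot:} Draw the following disjoint chords, away from the feet and the strips:

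\begin{itemize}
\item one across each piece of $N_v$ between consecutive feet, joining its outer arc to its inner arc;
\item inside the hole of each $N_v$, chords joining its inner arcs in a chain;
\item one between each two neighboring annuli.
\end{itemize}

The union of the arcs and the chords is connected. Hence we can select $l-1$ chords which join the components of $L$ in a tree. Attach a band along each of them. The bands respect orientations, because all the arcs are oriented as the boundary of $\bigcup N_v$. Give each band one full twist, of the handedness which makes both of its crossings positive.

The result is a switch diagram with $x=2(l-1)$ crossings, and its associated link is a knot. This is $K_G$.\\

\textbf{Proof of Theorem \ref{main}:} Smoothing the two crossings of a twisted band detaches it and leaves one small circle. So by (\ref{circles}) we have $O(\xi)=d+2|I(\xi)|+l-1$, and
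$$2d+x-O(\xi)=d+l-1-2|I(\xi)|.$$
Theorem \ref{switch} gives
$$g_4(K_G)=\varphi_w(K_G)=c_G-\alpha(G),\qquad\text{where } c_G=\frac{d+l}{2}.$$
In particular $c_G$ is an integer. There are $O(d^2)$ crossings outside the boxes, so $r=O(d^2)$ and the diagram has $O(d^3)$ crossings. Drawing it, counting the components of $L$ and selecting the chords all take polynomial time. $\square$\\

\textbf{Topologically slice knots:} M. Borodzik and P. Feller \cite{BF} showed that every knot is topologically concordant to a strongly quasipositive one. We need this with a polynomial bound, so we give a version of their argument.

Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil. It is topologically slice \cite{FQ}, has a Legendrian representative with Thurston-Bennequin number $1$ \cite{AM}, and is strongly quasipositive of genus one \cite{Ru}. In particular $s_n(J)=1$. We write $-K$ for the reversed mirror image of $K$.

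\begin{lemma}\label{top}
Given a diagram of a knot $K$, one can produce in polynomial time an integer $h$ and a diagram of a knot $K'$ such that $K\#K'$ is topologically slice and $s_n(K')=g_4(K')=h$.
\end{lemma}

\emph{Proof:} Seifert's algorithm gives a surface $S$ for $-K$. Let $h$ be its genus. Present $S$ as a disk with $2h$ bands, by a diagram of polynomial size. Its spine is a wedge of circles. Isotope the spine to a Legendrian graph, with $S$ tangent to the contact plane at the vertex, by the usual conversion of a diagram to a front. This uses polynomially many cusps and crossings. On each loop the contact framing then differs from the framing given by $S$ by an integer of polynomial size.

We can change this integer in two ways. Adding a zigzag to the loop lowers it by $1$ and does not change $S$ up to isotopy. Tying the Legendrian knot $J$ into the loop, and into its band with zero framing, raises it by $tb(J)+1=2$. After polynomially many such steps the two framings agree on every loop. The new surface $S'$ is then the ribbon of a Legendrian graph, and so it is a quasipositive Seifert surface \cite{BI}.

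Let $K'=\partial S'$. It is strongly quasipositive of genus $h$, so $s_n(K')=g_4(K')=h$. It is obtained from $-K$ by satellite operations whose companion $J$ is topologically slice. Hence it is topologically concordant to $-K$. $\square$\\

\textbf{Proof of Theorem \ref{hard}:} Deleting an isolated vertex lowers $\alpha$ by one, so we may assume that our graphs have none. Apply Lemma \ref{top} to $K_G$ and put $\widetilde K_G=K_G\#K'$, a topologically slice knot. Since $s_n$ is additive and $g_4$ is subadditive, Theorem \ref{main} gives
$$c_G+h-\alpha(G)=s_n(\widetilde K_G)\le g_4(\widetilde K_G)\le c_G+h-\alpha(G).$$
Thus $\alpha(G)\ge k$ if and only if $g_4(\widetilde K_G)\le c_G+h-k$, and the same holds with $s_n$ in place of $g_4$. Deciding whether $\alpha(G)\ge k$ is NP-complete \cite{Ka}. This proves $1)$, for topologically slice knots.

Deciding whether $\alpha(G)=k$ is both NP-hard and co-NP-hard \cite{PY}. We may assume that $k\le c_G$, since $\alpha(G)\le c_G$. The connected sum of $\widetilde K_G$ with $c_G+h-k$ copies of $-J$ is topologically slice, has a diagram of polynomial size, and has $s_n=k-\alpha(G)$. This proves $2)$, and completes the proof of $4)$.

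For $3)$ we use the fact that, for some $\delta>0$, it is NP-hard to approximate $\alpha$ within a factor $1+\delta$ on cubic graphs \cite{AK}. A cubic graph with $m$ vertices has $d=3m/2$ and $\alpha(G)\ge m/4$. Since $l\le4d$,
$$g_4(K_G)\le c_G\le\frac{5d}{2}=\frac{15m}{4}\le15\,\alpha(G).$$
So an approximation of $g_4(K_G)$ within a factor $1+\varepsilon$ determines $\alpha(G)=c_G-g_4(K_G)$ with an error of at most $15\varepsilon\,\alpha(G)$. For small $\varepsilon$ this is an approximation within a factor $1+\delta$. $\square$

\section{Remarks}

The surfaces in Theorem \ref{switch} are ribbon surfaces, and the lower bound $s_n$ is additive. So the ribbon genus and the stable $4$-genus of $K_G$ also equal $c_G-\alpha(G)$, and both are NP-hard to compute.

By Theorem \ref{hard}, the statement $g_4(K)>g$ is co-NP-hard. Unless NP $=$ co-NP, no method can therefore supply, for every knot, a proof of the sharp lower bound on its slice genus which can be checked in polynomial time. For the Seifert genus such proofs always exist \cite{La}. Part $4)$ shows that the difficulty is a smooth phenomenon, since it persists for knots whose topological slice genus is zero.

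We have not shown that it is NP-hard to decide whether a knot is slice, or ribbon. The genus in our reduction grows with the graph, and the knots with $s_n=0$ in part $2)$ are not claimed to be slice. We have also not treated the invariant $\tau$ from knot Floer homology, and it would be interesting to know whether $\tau(K_G)$ equals $g_4(K_G)$. Finally, all our knots are analyzed in an extreme homological degree. Diagrams with twists of both handednesses might encode problems higher in the polynomial hierarchy, and the exact complexity of Rasmussen's invariant is left open.

\begin{thebibliography}{99}

\bibitem{AHT} I. Agol, J. Hass and W. Thurston, The computational complexity of knot genus and spanning area, \emph{Trans. Amer. Math. Soc.} 358 (2006).

\bibitem{AM} S. Akbulut and R. Matveyev, Exotic structures and adjunction inequality, \emph{Turkish J. Math.} 21 (1997).

\bibitem{AK} P. Alimonti and V. Kann, Some APX-completeness results for cubic graphs, \emph{Theoret. Comput. Sci.} 237 (2000).

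\bibitem{BI} S. Baader and M. Ishikawa, Legendrian graphs and quasipositive diagrams, \emph{Ann. Fac. Sci. Toulouse Math.} 18 (2009).

\bibitem{BF} M. Borodzik and P. Feller, Up to topological concordance links are strongly quasipositive, \emph{J. Math. Pures Appl.} 132 (2019).

\bibitem{DHJM} Y. Dai, O. Hayman, A. Juh\'asz and L. Morellato, Computations of the slice genus and the unknotting number of links via machine learning, arXiv:2610.10206.

\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{G} B. Gornik, Note on Khovanov link cohomology, arXiv:math/0402266.

\bibitem{He} N. Heuer, Computing commutator length is hard, arXiv:2001.10230.

\bibitem{JVW} F. Jaeger, D. Vertigan and D. Welsh, On the computational complexity of the Jones and Tutte polynomials, \emph{Math. Proc. Cambridge Philos. Soc.} 108 (1990).

\bibitem{Ka} R. Karp, Reducibility among combinatorial problems, in \emph{Complexity of Computer Computations}, Plenum, 1972.

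\bibitem{KR} M. Khovanov and L. Rozansky, Matrix factorizations and link homology, \emph{Fund. Math.} 199 (2008).

\bibitem{KT} D. Koenig and A. Tsvietkova, NP-hard problems naturally arising in knot theory, \emph{Trans. Amer. Math. Soc. Ser. B} 8 (2021).

\bibitem{Kr1} D. Krasner, Equivariant $sl(n)$-link homology, \emph{Algebr. Geom. Topol.} 10 (2010); arXiv:0804.3751.

\bibitem{Kr2} D. Krasner, A computation in Khovanov-Rozansky homology, \emph{Fund. Math.} 203 (2009).

\bibitem{La} M. Lackenby, The efficient certification of knottedness and Thurston norm, \emph{Adv. Math.} 387 (2021).

\bibitem{Lee} E.S. Lee, An endomorphism of the Khovanov invariant, \emph{Adv. Math.} 197 (2005).

\bibitem{Le} L. Lewark, Rasmussen's spectral sequences and the $\mathfrak{sl}_N$-concordance invariants, \emph{Adv. Math.} 260 (2014).

\bibitem{LL} L. Lewark and A. Lobb, New quantum obstructions to sliceness, \emph{Proc. Lond. Math. Soc.} 112 (2016).

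\bibitem{Li} C. Livingston, Computations of the Ozsv\'ath-Szab\'o knot concordance invariant, \emph{Geom. Topol.} 8 (2004).

\bibitem{Lo1} A. Lobb, A slice genus lower bound from $sl(n)$ Khovanov-Rozansky homology, \emph{Adv. Math.} 222 (2009).

\bibitem{Lo2} A. Lobb, A note on Gornik's perturbation of Khovanov-Rozansky homology, \emph{Algebr. Geom. Topol.} 12 (2012).

\bibitem{MMSW} C. Manolescu, M. Marengon, S. Sarkar and M. Willis, A generalization of Rasmussen's invariant, with applications to surfaces in some four-manifolds, \emph{Duke Math. J.} 172 (2023).

\bibitem{MRST} A. de Mesmay, Y. Rieck, E. Sedgwick and M. Tancer, The unbearable hardness of unknotting, \emph{Adv. Math.} 381 (2021).

\bibitem{PY} C. Papadimitriou and M. Yannakakis, The complexity of facets (and some facets of complexity), \emph{J. Comput. System Sci.} 28 (1984).

\bibitem{Ra} J. Rasmussen, Khovanov homology and the slice genus, \emph{Invent. Math.} 182 (2010).

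\bibitem{Ro} L. Rozansky, A categorification of the stable $SU(2)$ Witten-Reshetikhin-Turaev invariant of links in $S^2\times S^1$, arXiv:1011.1958.

\bibitem{Ru} L. Rudolph, Quasipositivity as an obstruction to sliceness, \emph{Bull. Amer. Math. Soc.} 29 (1993).

\bibitem{St} M. Sto\v{s}i\'c, Khovanov homology of torus links, \emph{Topology Appl.} 156 (2009).

\bibitem{Wi} M. Willis, Khovanov homology for links in $\#^r(S^2\times S^1)$, \emph{Michigan Math. J.} 70 (2021).

\bibitem{Wu} H. Wu, On the quantum filtration of the Khovanov-Rozansky cohomology, \emph{Adv. Math.} 221 (2009).

\end{thebibliography}

\end{document}
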